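# The geometric Lang conjecture for very general hypersurfaces of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^n$ be a very general complex hypersurface of degree $d\ge n+2$. We prove that every rational curve on $X$ has degree at most $(n-4)/(d-n-1)$, and that every subvariety of $X$ not of general type is covered by rational curves. This proves Voisin's boundedness conjecture and, for these hypersurfaces, the geometric Lang conjecture, in the whole general type range.

## 1. Introduction

Let $X\subset\mathbb P^n$, $n\ge3$, be a very general hypersurface of degree $d$, with hyperplane class $H$. It is of general type exactly when $d\ge n+2$. In this range, Lang [L] conjectured that the subvarieties not of general type lie in a proper closed subset. Voisin [V2, Conjecture 3.9] conjectured that the rational curves on $X$ have bounded degree.

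The main previous results are the following.

- Building on Clemens, Ein and Voisin [C, E, V1], Pacienza [P] proved that all subvarieties are of general type if $d\ge 2n-2$ and $n\ge6$.
- Clemens–Ran [ClR], Riedl–Yang [RY] and Coskun–Riedl [CR2] reached $d\approx 3n/2$. By [CR2], the only rational curves are lines if $d\ge 3n/2$, and $X$ is algebraically hyperbolic outside its lines if $d\ge(3n+2)/2$.
- Abe [A] improved the Clemens–Ran bound for subvarieties of geometric genus zero. Bastianelli–Pacienza [BP] treated complete intersections.
- For $(n,d)=(3,6),(3,5),(4,6)$, the hypersurface is algebraically hyperbolic, by Xu [X], Coskun–Riedl [CR1] and Lou–Zhao [LZ] respectively.

Voisin's conjecture is asserted in preprints of B. Wang (see [W]), but the later literature [RY, BP] treats it as open. We do not use [W].

**Theorem 1.** Let $d\ge\max(n+2,7)$, and let the coefficients of the equation $F$ of $X$ be algebraically independent over $\mathbb Q$.

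**(a)** Every component of the family of rational curves of degree $e$ on $X$ has dimension $n-4-(d-n-1)e$. There are no such curves when this number is negative. Hence the union $Z$ of all rational curves on $X$ is closed, and is empty or of dimension at most $2n-2-d$.

**(b)** There is $\varepsilon=\varepsilon(d)>0$ such that $K_{\tilde Y}-\varepsilon H$ is pseudoeffective for every subvariety $Y\not\subset Z$ and every desingularization $\tilde Y$. So $Y$ is of general type, and every curve $C\not\subset Z$ satisfies $2g(C)-2\ge\varepsilon\deg C$.

**(c)** Every subvariety of $X$ not of general type is birationally fibred in rational curves over a variety of general type or a point. In particular $X$ contains no elliptic curve and no rational surface.

For the three pairs with $n+2\le d<7$, algebraic hyperbolicity and the classification of surfaces show that all subvarieties are of general type. Thus **both conjectures hold for all $n\ge3$ and $d\ge n+2$**.

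We say nothing about transcendental entire curves. Kobayashi hyperbolicity can hold only for $d\ge2n-2$; I have not been able to consult the recent preprint arXiv:2612.13488 on that problem.

**Method.** As in [C, E, V1, P], a subvariety with small canonical class forces the syzygy bundle $M_d$ to have a negative quotient. We measure the total negativity of $M_d$ beyond a fixed slope. A version of Castelnuovo's hyperplane section method bounds it from above, unless a rational curve of low degree passes through the generic point of the subvariety (§4). The Harder–Narasimhan filtrations deform with $X$, and this bounds it from below (§5). The two bounds are incompatible (§6).

Using a quotient of $M_1$ as a moving linear space comes from [CR1]. Lemma 4 is in the spirit of Gotzmann's persistence theorem and of the lifting theorems of Laudal and Strano.

We write $t_+=\max(t,0)$.

## 2. Curves of low degree

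**Lemma 2.** Put $\delta=d-n-1$.

1. For $e\le\max(2n-3,d-6)$, the rational curves of degree $e$ on $X$ form a family of dimension at most $n-4-\delta e$. It is empty if this number is negative.
2. Let $d=n+2$. A non-rational integral curve on $X$ of degree $e<d$ is a plane curve, and either $e=d-1$, or $e=d-2$ and $d\ge8$. For $(d,e)=(8,6)$ there are finitely many such curves, all smooth.

*Proof.* The case of lines is classical. Consider curves of geometric genus $g$ spanning a $\mathbb P^\rho$, with $\rho\ge2$. Put
$$a=e-\rho,\qquad b=n-\rho,\qquad \pi=\sum_{i\ge0}(a-i(\rho-1))_+ .$$
By Castelnuovo's estimate, $g\le\pi$, and such a curve imposes at least $de+1-\pi$ conditions on forms of degree $d$.

The curve is determined by its span, a birational plane projection, and $\rho-2$ sections of $\mathcal O(1)$ on its normalization. Integral plane curves of degree $e$ and genus $g$ depend on $3e+g-1$ parameters. Also $h^0(\mathcal O(1))=e+1$ if $g=0$, and $h^0(\mathcal O(1))\le e$ otherwise. So a nonempty family of such curves on $X$ has dimension $t$ with
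$$0\le t\le\begin{cases}n-4-\delta e-ab+\pi&(g=0),\\ g+\pi-2-\delta e-b(a-1)&(g\ge1).\end{cases}$$

Let $g=0$ and $e\le2n-3$. If $b=0$, then $\pi=a$ and $t<0$. If $b\ge1$, then $b(\rho-1)\ge n-2$, so $a\le(2b-1)(\rho-1)$. Therefore
$$\pi\le\tfrac a2\big(\lceil a/(\rho-1)\rceil+1\big)\le ab.$$
If instead $2n-3<e\le d-6$, then $\delta>e/2+3$ and $\pi\le e^2/2$, so $t<0$. This proves (1).

For (2), suppose $\rho\ge3$. Then $\pi\le(a+1)^2/4$, $b\ge a-1\ge0$ and $e\ge a+3$. Hence $t\le-a^2/2+2a-11/2<0$. For $\rho=2$ the bound reads
$$t\le3(n-2)-e(d-e)-(\pi-g),$$
and the assertions follow because $e\ge3$. ∎

## 3. Slopes and the key proposition

In §§3–6 we assume $d=n+2\ge7$. Let $Y$ be smooth and projective of positive dimension, and let $f:Y\to X$ be birational onto its image. Put $K=\mathbb C(Y)$, and let $x\in X(K)$ be the point given by $f$.

A class $\alpha\in N_1(Y)_{\mathbb R}$ is *movable* if it is nonnegative on effective divisors. By duality, a divisor is pseudoeffective if and only if it is nonnegative on all movable classes. Fix a nonzero movable class, **normalized by $H\cdot\alpha=d$**. Put
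$$\deg\mathcal F=c_1(\mathcal F)\cdot\alpha,\qquad \chi=K_Y\cdot\alpha .$$

After scaling, the coefficients of a nonzero polynomial over $K$ are sections of a line bundle $\mathcal L$ with no common divisorial zero. The *height* of the polynomial is $\deg\mathcal L\ge0$. Heights add under products, by Gauss's lemma. The height of a cycle in $\mathbb P^n_K$ is the height of its Chow form.

**Proposition 3.** There is $\eta=\eta(d)>0$ with the following property. If $\chi\le\eta$, then $X_K$ contains a geometrically integral rational curve $\Gamma$ through $x$, of degree at most $n-4$ and height less than $1$, lying in the linear span of $f(Y)$.

Until the end of §6 we assume that $\chi\le1$ and that no such $\Gamma$ exists.

### Conventions on sheaves

We ignore subsets of codimension two. We use the following results of [GKP] for a movable class on a complex projective manifold: torsion-free sheaves have Harder–Narasimhan (HN) filtrations, and reflexive tensor products of semistable sheaves are semistable. These filtrations commute with extension of the ground field.

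Slopes are listed with multiplicity. We often use that a subsheaf of a sheaf with nonnegative slopes, such as a globally generated sheaf, has at most the degree of the whole sheaf.

Put $c(\mathcal F)=\deg\mathcal F+\operatorname{rk}\mathcal F$ and
$$\nu(\mathcal F)=\max\{-c(\mathcal Q):\ \mathcal Q\text{ a quotient of }\mathcal F\}.$$
If the slopes of $\mathcal F$ modulo torsion are $-s_i$, then $\nu(\mathcal F)=\sum(s_i-1)_+$. The function $\nu$ is subadditive in short exact sequences.

### Syzygy bundles

Let $V_k$ be the space of forms of degree $k$, and let $M_k=\ker(V_k\otimes\mathcal O_Y\to\mathcal O_Y(k))$. Write the slopes of $M_1$ as $-a_i$, where
$$a_1\ge\dots\ge a_n\ge0,\qquad\sum a_i=d.$$
Put
$$\Delta(\lambda)=\sum(a_i-\lambda)_+,\qquad \phi(\lambda)=d-\Delta(\lambda)=\sum\min(a_i,\lambda).$$

Extend scalars to $\mathbb C(u_1,\dots,u_n)$. Let $\Lambda$ be the generic hyperplane, with equation $L=X_0-\sum u_iX_i$. The divisor $P=f^*\Lambda$ has degree $d$. It is **integral**, being the generic fibre of an integral incidence variety.

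Identify $W_k=V_k/LV_{k-1}$ with the forms of degree $k$ in $X_1,\dots,X_n$, and put
$$\bar M_k=\ker(W_k\otimes\mathcal O\to\mathcal O_P(k)).$$
Multiplication by $L$ gives exact sequences $0\to M_{k-1}\to M_k\to\bar M_k\to0$. In particular $\bar M_1=M_1$.

Let $I\subset\bar M_k$ be a step of the HN filtration whose quotient $N$ has negative degree. Then $E=(W_k\otimes\mathcal O)/I$ fits into
$$0\to N\to E\to\mathcal O_P(k)\to0,$$
and **$E$ is torsion-free**. Indeed, nonzero torsion would embed in $\mathcal O_P(k)$ and so have degree $d$, because $P$ is integral. The globally generated sheaf $E/\text{torsion}$ would then have degree $\deg N<0$.

For $\lambda\ge1$, let $I_k^\lambda\subset\bar M_k$ be the step with slopes $\ge-\lambda$. Define $N_k^\lambda$ and $E_k^\lambda$ accordingly, and put
$$r_k(\lambda)=\operatorname{rk}N_k^\lambda,\qquad y_k(\lambda)=-\deg N_k^\lambda-\lambda r_k(\lambda).$$
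Thus $y_k(\lambda)$ is the maximum of $-\deg-\lambda\operatorname{rk}$ over the quotients of $\bar M_k$. It is continuous, with right derivative $-r_k(\lambda)$.

We omit $\lambda$ when $\lambda=1$, and put $h_k=\deg E_k=d-y_k-r_k\ge0$. Finally, set
$$S=y_1+\dots+y_d-4.$$
Subadditivity gives
$$\nu(M_{d-1})\le S+4,\qquad \nu(M_d)\le S+4.\tag{1}$$

## 4. The upper bound

Fix $k\ge1$ and a general linear form $w_0\in W_1$ with complex coefficients. Put $D(\lambda)=y_k(\lambda)-y_{k+1}(\lambda)$.

Multiplication by a linear form respects the HN filtrations, and $\bar M_{k+1}/w_0\bar M_k$ is trivial in codimension one. So the cokernel $\mathcal C$ of $w_0:N_k^\lambda\to N_{k+1}^\lambda$ has nonnegative degree. The image is a quotient of $\bar M_k$, and therefore
$$D(\lambda)\ge\deg\mathcal C+\lambda\operatorname{rk}\mathcal C\ge\big(r_{k+1}(\lambda)-r_k(\lambda)\big)_+.\tag{2}$$

**Lemma 4.** Suppose that $r_k(\lambda)=r_{k+1}(\lambda)=r>0$ and
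$$D:=D(\lambda)<\min\Big(1,\frac d{2r+1}\Big).$$
Then $X_K$ contains a geometrically integral curve $\Gamma$ through $x$, of degree $e\le r$ and height at most $D$, lying in the span of $f(Y)$. Moreover $\Gamma\cap\Lambda$ imposes independent conditions on forms of degree $k$.

*Proof.* We omit the superscript $\lambda$.

*Step 1: a finite subscheme of $\Lambda$.* By (2), $w_0:E_k\to E_{k+1}$ is generically bijective. Its determinant vanishes on a divisor $\mathcal D$ of degree $D<d$, so $P\not\subset\mathcal D$. For $w\in W_1$ put
$$A_w=w_0^{-1}w:E_k\to E_k(\mathcal D).$$

The map $w'A_w-wA_{w'}$ vanishes after evaluation on $P$, so it sends $E_k$ to $N_{k+1}(\mathcal D)$. The source is globally generated, and the slopes of the target are less than $D-\lambda<0$. Hence this map is zero, and the $A_w$ commute.

Let $R$ be the local ring at the generic point of $P$. The stalk of $E_k$ there is generated by $w_0^k$ over $R[A_w:w\in W_1]$, so it is identified with this finite free $R$-algebra. Evaluation at $x$ is a homomorphism from this algebra to the residue field of $R$. Choose a minimal prime contained in its kernel.

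This prime defines a closed point $z$ of $\Lambda$ over $K(u)$, of degree $e\le r$, which specializes to $x$ at a place above $P$. It imposes independent conditions in degree $k$. Its Chow form $\Theta(w)$ divides $\det(w:E_k\to E_{k+1})$. So the line bundle $\mathcal L$ of $\Theta$ has degree at most $D$.

We will use the following observation.

> (∗) If $G$ is a section of $\bar M_j\otimes\mathcal L'$ and $jD+e\deg\mathcal L'<d$, then $G(z)=0$.

Indeed, the resultant of $G$ and $\Theta$ is a section of $\mathcal L^j\otimes\mathcal L'^e$ that vanishes on $P$, and $\deg P=d$.

Since $D<1$, (∗) shows that $z$ lies on $X$ and in the span of $f(Y)$.

*Step 2: as $\Lambda$ varies, $z$ traces a curve.* Normalize $w_0(z)=1$ and write $\partial_i=\partial/\partial u_i$. The bundle $\mathcal L$ is defined over $\mathbb C$, so the $\partial_i$ act on its sections. For general $w_1$, the form
$$G(X)=\Theta\big(w_0(X)w_1-w_1(X)w_0\big)$$
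vanishes at $z$, and is therefore a section of $\bar M_e\otimes\mathcal L$.

Locally $G(x)=L(x)s$, so $(\partial_iG)(x)=-x_is$ on $P$. Thus $X_j\partial_iG-X_i\partial_jG$ is a section of $\bar M_{e+1}\otimes\mathcal L$. It vanishes at $z$ by (∗), since $(2e+1)D<d$. Differentiating $G(z)=0$ now gives
$$dG_z(z_j\partial_iz-z_i\partial_jz)=0.$$
As $w_1$ varies, the $dG_z$ span the cotangent space of $\Lambda$. Hence $\partial_iz=z_i\tau$ for a vector $\tau$ independent of $i$.

The remaining coordinate $z_0=\sum u_jz_j$ satisfies $\partial_iz_0=z_i(1+\sum u_j\tau_j)$. So the Jacobian of $(z_0,\dots,z_n)$ with respect to $u$ has rank one. The closure of $z$ in $\mathbb P^n_K$ is therefore an integral curve $\Gamma$. It lies in $X_K$ and in the span of $f(Y)$.

*Step 3: properties of $\Gamma$.* The generic hyperplane section of $\Gamma$ is integral, so it equals $z$. Thus $\deg\Gamma=e$, and $\Theta(w)$ is proportional to the Chow form $\mathrm{Ch}_\Gamma(L,w)$. The latter, as a polynomial in $w$, has no divisorial zero, because containing a component of a given 1-cycle imposes at least two conditions on a hyperplane. So $\Gamma$ has height $\deg\mathcal L\le D$.

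Along $P$, the form $\Theta(w)$ is divisible by $w(x)$. So a general linear space of codimension two through $x$ meets $\Gamma$, which means that $x\in\Gamma$.

If $\Gamma$ had several geometric components, they would be conjugate and would all contain $x$. Then $w(x)^2$ would divide $\Theta$ along $P$. The discriminant of the binary form $G$, a nonzero section of $\mathcal L^{2e-2}$, would vanish on $P$. This is impossible, as $(2e-2)D<d$. ∎

For $y,r\ge0$ define
$$\Psi(y,r)=\tfrac12y(r+1)+\tfrac1{16}(3y-r)_+^2 .$$
This function is nondecreasing in each variable, and
$$\Psi(y,r)\le\tfrac12y(y+1)+\tfrac1{16}(y+r)^2,\tag{3}$$
with equality when $r\le3y$.

**Lemma 5.** We have
$$S+\tfrac{31}8\le\Psi(y_1,r_1),\qquad S+\tfrac{31}8\le y_1+\Psi(y_2,r_2).\tag{4}$$
If $y_1\ge r_1+1$, then $y_2\le y_1-1$.

*Proof.* Call $k\le d$ *exceptional* if Lemma 4 applies for some $\lambda$. The resulting curve has degree $e\le r_k<d$. By Lemma 2(1) and our standing assumption, it is not rational. By Lemma 2(2) it is a plane curve, so the independence statement gives $k\ge e-1$.

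If $(d,e)=(8,6)$, the curve is constant, so $Y$ is a smooth plane sextic. This contradicts $\chi\le1$. In the other cases $3e\ge2d+3$. Hence an exceptional $k$ satisfies $k>2$ and, since the $y_j$ are nonincreasing,
$$\sum_{j=k}^dy_j\le(d-e+2)y_k\le\tfrac12(e+1)y_k\le\Psi(y_k,r_k).$$

Now let $k$ be non-exceptional with $r_k>0$. Write $y,r,h$ for the invariants at $k$, and $y',r'$ for those at $k+1$. One of the following holds:

- (i) $r'>r$ and $y-y'\ge r'-r$;
- (ii) $r'\le r$ and $y-y'\ge\min(1,d/(2r+1))$;
- (iii) $r'<r$ and $y-y'\ge y/r$.

If $r'>r$, this is (2). Otherwise, take the least $\lambda\ge1$ with $r_{k+1}(\lambda)\ge r_k(\lambda)$. On $[1,\lambda)$ the function $D$ has slope at most $-1$, so $D(1)\ge D(\lambda)+\lambda-1$. If $r_k(\lambda)>0$, then (2) and non-exceptionality give (ii). If $r_k(\lambda)=0$, then $\lambda-1\ge y/r$, which gives (iii).

The last assertion of the lemma follows, since $d\ge y+r$. We also see that $h$ does not decrease at such a step.

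We now estimate $\Psi(y,r)-\Psi(y',r')$. Put $u=3y-r$. We use the inequality $u_+^2-(u-t)_+^2\ge2tu-t^2$, valid for $t\ge0$. For $y\ge1$ it gives
$$\Psi(y,r)-\Psi(y-1,r+1)\ge\tfrac12(r+2-y)+\tfrac u2-1=y.$$
By iteration and monotonicity, $\Psi$ drops by at least $y$ in case (i), and in case (ii) when $2r+1\le d$. The same holds in case (iii), because
$$\Psi(y-y/r,\,r-1)\le\Psi(y,r)-y.$$

There remains case (ii) with $\theta=d/(2r+1)<1$. Here $\theta>1/2$. Using $d=4y-u+h$, we get
$$\Psi(y,r)-\Psi(y-\theta,r)=y+\frac{h+\theta-u}4+\frac{u_+^2-(u-3\theta)_+^2}{16}.$$
The last term is at least $(u-1)/4$. This is clear if $u\le3\theta$. If $u>3\theta$, then $3\theta(2r+1)\ge4r+u$ forces $3\theta\ge2$, and we take $t=2$ above.

So the drop is at least $y+(h+\theta-1)/4$. Such a step increases $h$ by more than $1/2$. Hence only the first such step can fall short of $y$, and it does so by at most $1/8$.

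Summing up to $d$, or up to the first exceptional index, gives $\sum_{j=k}^dy_j\le\Psi(y_k,r_k)+1/8$ for $k=1,2$. This is (4). ∎

## 5. The lower bounds

Choose derivations of $\mathbb C$ dual to the coefficients of $F$. Let $\mathcal T$ be the sheaf of derivations of $\mathcal O_Y$ whose restriction to $\mathbb C$ lies in the $\mathcal O_Y$-span of these. Geometrically, $\mathcal T$ is the tangent sheaf of a family of subvarieties deforming with $X$, restricted to $Y$.

The map $\partial\mapsto\partial F$ gives an exact sequence
$$0\to T_Y\to\mathcal T\to V_d\otimes\mathcal O\to0.$$
There is also a map $\mathcal T\to f^*T_{\mathbb P^n}$, $\partial\mapsto\partial x$, and
$$(\partial F)(x)+dF_x(\partial x)=0.\tag{5}$$
Since $df$ is injective as a map of sheaves, the kernel of $\partial\mapsto\partial x$ embeds in $M_d$. We extend all these derivations by $\partial u_i=0$.

When $r_2>0$ and $\binom{p+2}2>r_2+h_2$, put
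$$v(p)=y_2-\frac{r_2h_2}{\binom{p+2}2-r_2}.$$

**Lemma 6.** Let $1\le p_0\le\rho\le n$, with $\rho=n$ or $a_\rho>a_{\rho+1}$. Suppose $v(p)$ is defined for $p_0\le p<\rho$. Then
$$S+\chi\ \ge\ n\sum_{i\le\rho}(a_i-1)-\rho(d-\rho)+\sum_{p=p_0}^{\rho-1}v(p).$$
For $\rho=n$ the first two terms on the right cancel.

*Proof.* Let $I\subset\bar M_1$ be the HN step of corank $\rho$, and let $E=(W_1\otimes\mathcal O)/I$. Then $E$ is torsion-free of degree $h=d-\sum_{i\le\rho}a_i$. At the generic point of $P$, the differentials of the forms in $I$ cut out a subspace $\Xi\subset T_x\Lambda$ of dimension $\rho-1$.

*Step 1: quadrics with independent differentials.* For $p=\rho-1,\dots,p_0$ in turn, suppose $\dim\Xi=p$. We construct a semistable sheaf $\mathcal G_p$ with
$$0\le-\mu(\mathcal G_p)\le \frac{h_2}{\binom{p+2}2-r_2}<1,$$
and a map $\mathcal G_p\to I_2$, such that some local section has nonzero differential on $\Xi$. We then replace $\Xi$ by the kernel of that differential.

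Choose a general $U\subset W_1$ of dimension $p+1$. The projection to $\mathbb P^p$ given by $U$ is defined at $x$, and its differential is an isomorphism on $\Xi$. The kernel of $\operatorname{Sym}^2U\otimes\mathcal O\to E_2$ has rank at least $\binom{p+2}2-r_2$ and degree at least $-h_2$. Let $\mathcal G_p$ be its maximal destabilizing subsheaf.

This subsheaf is saturated, so its fibre at $P$ contains a nonzero quadric. If some quadric in that fibre is smooth at $x$, use the inclusion $\mathcal G_p\subset I_2$. Otherwise, take a general partial derivative and multiply by a general element of $U$. This defines a map $\mathcal G_p\to\bar M_2$ with nonzero differential on $\Xi$. It lands in $I_2$ because $\mu(\mathcal G_p)>-1$.

Altogether we obtain $q=n-p_0$ independent differentials.

*Step 2: differentiating the equations.* Differentiation of coefficients gives $\mathcal O$-linear maps
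$$\mathcal T\to I^*\otimes E,\qquad \mathcal T\to\mathcal G_p^*\otimes E_2.$$
If $G$ is a section of $\bar M_k$ and $G(x)=L(x)s$, then on $P$
$$(\partial G)(x)=-(dG_x-s\,dL)(\partial x).\tag{6}$$

The $\mathcal G_p$ need not have rank one, so we pass to symmetric powers. Put $\mathcal U=\bigotimes_p\operatorname{Sym}^m\mathcal G_p^*$, of rank $R$. Let $\mathcal U_p$ be the same product with $m+1$ in place of $m$ in the $p$-th factor. These sheaves are semistable, and $\operatorname{rk}\mathcal U_p/R\to1$ as $m\to\infty$. Put $c'=c-\mu(\mathcal U)\operatorname{rk}$. Multiplication gives a map
$$\sigma:\mathcal U\otimes\mathcal T\to(\mathcal U\otimes I^*\otimes E)\oplus\bigoplus_p(\mathcal U_p\otimes E_2).$$
All slopes of the target are at least $\mu(\mathcal U)$. Hence
$$c'(\operatorname{im}\sigma)/R\le nh+\rho(n-\rho)+\sum_p(d-v(p))+o(1).$$

Let $\mathcal J$ be the image of $\ker\sigma$ in $\mathcal U\otimes f^*T_{\mathbb P^n}$. Choose a $q$-dimensional subspace $T_0\subset T_x\Lambda$ on which our differentials are independent. At the generic point of $P$, an element of $\mathcal U\otimes T_0$ is a polynomial map $\xi:\prod_p\mathcal G_p\to T_0$. If it comes from $\mathcal J$, then by (6) its value at $(G_p)_p$ is killed by the differentials of $I$ and of every $G_p$. For general $(G_p)_p$ this value is therefore zero, so $\xi=0$.

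Thus the image of $\mathcal J$ in the fibre along $P$ has dimension at most $(n-q)R$. Since $f^*T_{\mathbb P^n}(-P)$ is globally generated of degree $d$,
$$c'(\mathcal J)/R\le(n-q+1)d+n.$$

*Step 3: the count.* The kernel $\mathcal K$ of $\ker\sigma\to\mathcal J$ embeds in $\mathcal U\otimes M_d$. Hence
$$\nu(M_d)\ge c'(\mathcal K)/R-c(M_d)=c(\mathcal T)-c(M_d)-\frac{c'(\operatorname{im}\sigma)+c'(\mathcal J)}R.$$
Now $c(\mathcal T)-c(M_d)\ge d^2+2-\chi$, and $d^2+2-(n+1)d-n=4$. Let $m\to\infty$ and apply (1). ∎

Let $\mathcal N=f^*T_X/T_Y$ and $\mathcal E=f^*T_{\mathbb P^n}/T_Y$. There is an exact sequence
$$0\to\mathcal N\to\mathcal E\to\mathcal O(d)\to0,$$
and $\mathcal E(-1)$ is globally generated. By (5), evaluation lifts to a map $\psi:V_d\otimes\mathcal O\to\mathcal E$.

Write the slopes of $\mathcal N/\text{torsion}$ that are less than $-1$ as $-1-t_l$. Since $\deg\mathcal N=\chi-d$ and $\operatorname{rk}\mathcal N\le d-4$,
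$$\sum_l t_l\ge4-\chi.\tag{7}$$

**Lemma 7.**

1. $S+\chi\ge\sum_l\phi(t_l)$.
2. Let $1<\lambda\le1+\max t_l$ and $\rho=\#\{i:a_i\ge\lambda\}$. Then $\rho\ge1$ and $(\rho+2)\Delta(\lambda)\ge d-\rho\lambda$.

*Proof.* (1) Let $N$ be the HN quotient of $\mathcal N$ with slopes $-1-t_l$, and let $E$ be the corresponding quotient of $\mathcal E$. Let $\mathcal B$ be the image of
$$V_{d-1}\otimes\mathcal O\to V_1^*\otimes E,\qquad G\mapsto(\ell\mapsto\psi(\ell G)).$$
Restriction to $M_1$ maps $\mathcal B$ to $M_1^*\otimes N$, with kernel contained in the globally generated sheaf $E(-1)$. Therefore
$$c(\mathcal B)\le c(E(-1))+\sum_{i,l}(a_i-t_l)_+=c(\mathcal O(d-1))-\sum_l\big(t_l+\phi(t_l)\big).$$
Evaluation factors through a surjection $\mathcal B\to\mathcal O(d-1)$, whose kernel is a quotient of $M_{d-1}$. So $\nu(M_{d-1})\ge\sum(t_l+\phi(t_l))$. Now apply (1) and (7).

(2) This time let $N\neq0$ be the HN quotient of $\mathcal N$ with slopes $\le-\lambda$, and let $E$ be the corresponding quotient of $\mathcal E$. Let $I\subset M_1$ be the HN step with slopes $>-\lambda$. Put $Q=M_1/I$ and $\mathcal A=(V_1\otimes\mathcal O)/I$.

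By slopes, $\psi:V_d\otimes\mathcal O\to E$ kills $I\cdot V_{d-1}$, so it factors through $\operatorname{Sym}^d\mathcal A$. Let $\mathcal A_+\subset\mathcal A$ be the maximal destabilizing subsheaf. Its slope satisfies
$$s\ge\frac{d-\rho\lambda-\Delta(\lambda)}{\rho+1}\ge0.$$
The map $\mathcal A_+\to\mathcal O(1)$ is nonzero, because $Q$ has negative slopes.

Suppose that $\rho=0$ or $s>a_1-\lambda$. By slopes again, $\psi$ kills $Q\cdot\mathcal A_+\cdot V_{d-2}$. At the generic point, this is the kernel of evaluation on $\mathcal A_+\cdot V_{d-1}$. So $\psi(\mathcal A_+\cdot V_{d-1})$ has rank one and is isomorphic to its image in $\mathcal O(d)$. Its degree is at least $s+d(d-1)$.

The quotient of $E$ by this subsheaf has positive rank and degree at most $d-s+\deg N<d$. This contradicts the global generation of $E(-1)$. Hence $\rho\ge1$ and $s\le a_1-\lambda\le\Delta(\lambda)$, as required. ∎

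## 6. Proof of Proposition 3

Suppose the proposition fails for every $\eta$, and take a sequence of counterexamples with $\limsup\chi\le0$. The invariants $a_i,t_l,y_k,r_k$ are bounded in terms of $d$. Pass to a subsequence on which the real invariants converge, the finitely many integer invariants used below are constant, and $\max t_l$ stays on one side of each of $3/2$ and $2$.

The inequalities of Lemmas 5–7 and (7) then hold for the limits, with $\chi=0$. We show that they are inconsistent.

### Step 1: $y_1<r_1+3$ and $y_2\le\lceil d/2\rceil$

For $\rho=\#\{a_i\ge\lambda\}$ or $\rho=\#\{a_i>\lambda\}$, Lemma 6 gives
$$S\ge n\Delta(\lambda)+\rho\big(\rho-2+n(\lambda-2)\big).\tag{8}$$
For $\rho=0$ this says $S\ge0$, which is the case $\rho=n$ of that lemma. Taking $\lambda=1$,
$$S\ge ny_1-r_1(d-r_1)=y_1^2-2y_1+h_1(y_1-r_1).\tag{9}$$

If $y_1\ge r_1+3$, then (4) and (9) give $y_1^2-2y_1+\frac{31}8\le\Psi(y_1,y_1-3)$. This reads $4y_1^2-28y_1+53\le0$, which is impossible.

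So $y_1<r_1+3$. Either $y_1\le r_1+1$, or $y_2\le y_1-1$ by Lemma 5. Since $y_2\le y_1\le d-r_1$, both alternatives give $y_2\le\lceil d/2\rceil$.

### Step 2: lower bounds for $S$

We claim that
$$S\ge2n-\tfrac2d\ \ (n\ge5),\qquad S>17.9\ \ (n=8),\qquad S\ge\tfrac94n\ \ (n\ge9).\tag{10}$$

Minimizing the right side of (8) over $\rho$ gives
$$ny_1\le S+\tfrac{d^2}4,\qquad n\Delta(\tfrac32)\le S+\tfrac{(n+4)^2}{16},\qquad n\Delta(2)\le S+1.\tag{11}$$
If $1<\lambda\le1+\max t_l$, then (8) and Lemma 7(2) give, for some integer $\rho\ge1$,
$$S\ge n\frac{(d-\rho\lambda)_+}{\rho+2}+\rho\big(\rho-2+n(\lambda-2)\big).\tag{12}$$

If $\max t_l\ge2$, then (12) with $\lambda=3$ gives $S\ge2n$. If $\max t_l\le2$, then Lemma 7(1), (7) and the concavity of $\phi$ give
$$S\ge2\phi(2)\ge2d-2(S+1)/n.$$
This proves the first bound.

Let $n\ge8$. If $\max t_l\ge3/2$, then (12) with $\lambda=5/2$ gives $S\ge9n/4$. This is immediate for $\rho\ge5$, and follows by substitution for $\rho=1,2,3,4$. If $\max t_l\le3/2$, concavity gives $S\ge2\phi(3/2)+\phi(1)$. By (11),
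$$8(n+3)S\ge21n^2+32n-24.$$
The other two bounds follow.

### Step 3: the cases $5\le n\le8$

Put $T=S+31/8$. By (10), $T$ exceeds $13.5,\ 15.6,\ 17.6,\ 21.7$ for $n=5,6,7,8$ respectively. By (3) and (4), $y_1>4$. Hence $2\le r_1\le n-3$.

The pair $(n,r_1)=(8,5)$ is excluded because $\Psi(5,5)=21.25$. When $r_1=4$, the values $\Psi(4.6,4)<17.6$ and $\Psi(5.2,4)<21.7$ give the lower bounds for $y_1$ in the table below.

By (4) and (9), the convex function
$$\omega(y)=\Psi(y,r_1)-\tfrac{31}8-ny+r_1(d-r_1)$$
is nonnegative at $y_1$. In the ranges below it does not increase with $n$, so each row is evaluated at its smallest $n$.

| $n$ | $r_1$ | range of $y_1$ | $\omega$ at the endpoints |
|---|---|---|---|
| $5,\dots,8$ | 2 | $[4,5]$ | $-1.625,\ -0.8125$ |
| $7,8$ | 3 | $[4,6]$ | $-0.8125,\ -1.8125$ |
| $8$ | 4 | $[5.2,6]$ | $-0.065,\ -0.625$ |
| $6$ | 3 | $[4,5]$ | $0.1875,\ 0.125$ |
| $7$ | 4 | $[4.6,5]$ | $1.4275,\ 1.1875$ |

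Only the last two rows survive. In both, $\Psi(y_2,r_2)\ge T-5>6+d^2/16$. So $y_2>3$ by (3), and $r_2+h_2<n-1$. Lemma 6 with $\rho=r_1$ and $p_0=r_1-1$ then gives $v(r_1-1)\le\omega(y_1)$. But
$$v(2)\ge3-\frac{r_2(5-r_2)}{6-r_2}\ge1\quad(n=6),\qquad v(3)\ge3-\frac{r_2(6-r_2)}{10-r_2}\ge\frac53\quad(n=7).$$
Both contradict the table.

### Step 4: the cases $n\ge9$

Write $y,r,h,\Psi$ for $y_2,r_2,h_2,\Psi(y_2,r_2)$. From (4), (10) and (11),
$$\Psi-\tfrac12>\tfrac89S\ge2n.\tag{13}$$
We have $\Psi\le\Psi(y,d-y)$, and the latter increases with $y$. At $y=4$ it is less than $2n$. At $y=4.2$ it is less than $2n+\frac12$, provided $n\le20$. Hence
$$y>4,\qquad r\le n-3,\qquad\text{and}\qquad y>4.2\ \text{ if }n\le20 .$$

Take $p_0=\lceil n/3\rceil$ and $q=n-p_0$. Then $\binom{p_0+2}2\ge n>r+h$. For $n/3\le p\le n$,
$$(p+1)(p+2)-2r\ \ge\ p^2+3p+8-2n\ \ge\ \tfrac65\big(p-\tfrac n9\big)\big(p+1-\tfrac n9\big).$$
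For the second inequality, the difference is concave in $p$. Its values at the endpoints are $\frac7{135}n^2-\frac{19}{15}n+8$ and $\frac7{135}n^2-\frac1{15}n+8$, and both are positive.

Lemma 6 with $\rho=n$ and a telescoping sum now give
$$S\ge q\Big(y-\frac{135\,rh}{16n^2}\Big).$$
Put $m=n-1$ for $n\ge10$, and $m=9$ for $n=9$. Then $3q/2\ge m$, and (13) yields
$$\frac{16}{27}y<\frac{\Psi-\frac12}m+\frac{5rh}{n^2}.\tag{14}$$
Put $z=2\Psi/(y(n-1))$. Since $\Psi>2n$, (14) implies
$$\frac{32}{27}<z\Big(1+\frac{5rh}{2n^2}\Big).\tag{15}$$

*Case A: $r\ge3y$.* Here $z=(r+1)/(n-1)$, so $r\le zn$ and $h\le(1-z)n$. The right side of (15) is at most $z+\frac52z^2(1-z)$. This is less than $1.13$ on $[0,1]$, a contradiction.

*Case B: $r\le3y$ and $y\le(n+1)/5$.* Here $n\ge21$, and $z\le(3y+1)/(n-1)\le0.71$. As $rh\le n^2/4$, the right side of (15) is less than $1.16$, a contradiction.

*Case C: $\max(4.2,(n+1)/5)\le y\le\lceil d/2\rceil$.* Put $\gamma=5/(n+1)$ for $n\ge10$, and $\gamma=5/9$ for $n=9$. Substitute (3) and $r=d-y-h$ in (14). We get $g(y)<\ell(y)$, where
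$$g(y)=\tfrac{16}{27}my-\tfrac12(y^2+y-1)-\tfrac{d^2}{16},$$
$$\ell(y)=\max_{0\le h\le d}\Big\{h\big(\gamma(d-y)-\tfrac d8\big)-\big(\gamma-\tfrac1{16}\big)h^2\Big\}.$$

The function $g$ is concave and $\ell$ is convex. So it suffices to show that $g>\ell$ at both ends of an interval containing the range of $y$. For $n\ge38$ we have $\ell=0$. For $n\le37$,
$$\ell(y)\le\frac{(\gamma(d-y)-d/8)_+^2}{4\gamma-1/4}.$$

At the left end:

- For $n=9$, we have $g(4.2)>4.4$ and $\ell(4.2)<3$.
- For $10\le n\le20$, we have $\gamma(d-4.2)-\frac d8=\frac{39}8-\frac{16}{n+1}-\frac{n+1}8<\sqrt{4.2}$. So $\ell(4.2)\le16.8(n+1)/(79-n)$. This bound is convex in $n$, and is below $2.7$ at $n=10$ and below $6$ at $n=20$. The value $g(4.2)$ is concave in $n$, and exceeds $2.9$ and $6.6$ at these two points.
- For $n\ge21$ and $y=(n+1)/5$, we have $g>0.036n^2-0.39n>7.6$. For $21\le n\le37$ we have $\ell\le\frac{(38-n)^2(n+1)}{16(79-n)}<7$.

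At the right end:

- For $n=9,10$, we have $g(6)\ge2.5$ and $\ell(6)<1$.
- For $n\ge11$ and $y=(n+3)/2$, we have $g>0.108n^2-0.66n-2.52>3$. Here $\gamma(d-y)=5/2$, which gives $\ell<1$.

Every case is contradictory, and Proposition 3 is proved. ∎

## 7. Proof of Theorem 1

First let $d=n+2$. Call a rational curve *short* if its degree is at most $n-4$.

**Lemma 8.** If $Y\subset X$ is covered by short curves, then exactly one short curve in $Y$ passes through a very general point of $Y$.

*Proof.* On a desingularization of $Y$, rational curves through a very general point are free, and two free curves that meet can be smoothed to a free curve [K, II.3.11 and II.7.6].

Let $e$ be the largest degree of a covering family of short curves. If two distinct short curves pass through the point, we may take one of them to have degree $e$. A general smoothing is birational onto its image, since the limit cycle is reduced. Its degree lies in $(e,2n-8]$. By Lemma 2(1) it is short, which contradicts the choice of $e$. ∎

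Such a $Y$ therefore has a rational fibration $Y\dashrightarrow B(Y)$ whose general fibres are its short curves. Call a subvariety *standard* if it is of general type, or if it is covered by short curves and $B(Y)$ is of general type or a point.

**Lemma 9.** Every positive-dimensional subvariety of $X$ is standard.

*Proof.* Let $Y$ be a non-standard subvariety of maximal dimension. We first find a curve $\Gamma$ as in Proposition 3 whose general specialization $\Gamma_y$ is not contained in $Y$.

Suppose $Y$ is not covered by short curves. As $K_{\tilde Y}$ is not big, $K_{\tilde Y}-(\eta/d)H$ is negative on some movable class. Proposition 3 gives the required curve.

Suppose instead that $Y$ is covered by short curves, of degree $e$. Choose smooth projective models $\pi:\tilde Y\to B$ of the fibration such that $B$ maps to the Chow variety. Let $\mathcal L$ be the pullback to $B$ of the Chow polarization. It is big, and $\pi_*(H^2)=\mathcal L$. Since $B$ has positive dimension and is not of general type, there is a movable class $\beta$ on $B$ with
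$$e\,K_B\cdot\beta<s:=\mathcal L\cdot\beta .$$

Let $\Phi$ be a general fibre of $\pi$. Define a class $\alpha$ on $\tilde Y$ by
$$A\cdot\alpha=\pi_*(A\cdot H)\cdot\beta+(e-1)s\,(A\cdot\Phi).$$
It is nonnegative on effective divisors $A$, so it is movable.

A general hyperplane section $D$ of $\tilde Y$ has degree $e$ over $B$. The pushforward of its ramification divisor is bounded by the discriminant of a general projection of its fibres to $\mathbb P^1$. This discriminant is a section of $\mathcal L^{2e-2}$. By adjunction,
$$K_{\tilde Y}\cdot\alpha\le eK_B\cdot\beta+(2e-2)s-s-2(e-1)s<0.$$
On the other hand, $H\cdot\alpha=s+e(e-1)s\le e^2s$, so
$$\pi^*\mathcal L\cdot\alpha=es>H\cdot\alpha/d.$$
After normalizing $\alpha$, the fibre of $\pi$ through $x$ therefore has height greater than $1$. So the curve $\Gamma$ given by Proposition 3 is not this fibre. By Lemma 8, $\Gamma_y\not\subset Y$ for general $y$.

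In both cases the curves $\Gamma_y$ sweep out a variety $Y^+\supset Y$ of dimension $\dim Y+1$. By Lemma 8, the map $y\mapsto\Gamma_y$ is a dominant rational map $Y\dashrightarrow B(Y^+)$. The two varieties have the same dimension. As $Y$ is not of general type, neither is $B(Y^+)$. So $Y^+$ is not standard, contradicting maximality. ∎

Now let $d\ge\max(n+2,7)$ be arbitrary. Write $X=X'\cap\mathbb P^n$, where $X'\subset\mathbb P^{d-2}$ has degree $d$ and algebraically independent coefficients.

Lemma 9 for $X'$ gives (c). It also shows that every rational curve on $X$ has degree at most $d-6$.

Lemma 2(1) for $X$ then gives the upper bound on dimensions in (a). The opposite inequality is the standard lower bound from deformation theory [K, II.1]. Limits of rational curves of bounded degree are unions of rational curves, so $Z$ is closed. Its dimension is at most $n-3-(d-n-1)=2n-2-d$.

For (b), take $\varepsilon=\eta(d)/d$. If $K_{\tilde Y}-\varepsilon H$ is not pseudoeffective, Proposition 3 for $X'$ gives a rational curve through a general point of $Y$. This curve lies in the linear span of $Y$, hence in $X$. So $Y\subset Z$. ∎

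## References

- [A] T. Abe, *Subvarieties of geometric genus zero of a very general hypersurface*, Algebr. Geom. 10 (2023).
- [BP] F. Bastianelli, G. Pacienza, *Subvarieties of complete intersections of large degree*, arXiv:2602.13083.
- [C] H. Clemens, *Curves on generic hypersurfaces*, Ann. Sci. École Norm. Sup. 19 (1986).
- [ClR] H. Clemens, Z. Ran, *Twisted genus bounds for subvarieties of generic hypersurfaces*, Amer. J. Math. 126 (2004).
- [CR1] I. Coskun, E. Riedl, *Algebraic hyperbolicity of the very general quintic surface in $\mathbb P^3$*, Adv. Math. 350 (2019).
- [CR2] I. Coskun, E. Riedl, *Clustered families and applications to Lang-type conjectures*, arXiv:2010.11301.
- [E] L. Ein, *Subvarieties of generic complete intersections*, Invent. Math. 94 (1988).
- [GKP] D. Greb, S. Kebekus, T. Peternell, *Movable curves and semistable sheaves*, Int. Math. Res. Not. (2016), arXiv:1408.4308.
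- [K] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.
- [L] S. Lang, *Hyperbolic and Diophantine analysis*, Bull. Amer. Math. Soc. 14 (1986).
- [LZ] S. Lou, J. Zhao, *Algebraic hyperbolicity of very general hypersurfaces in projective spaces*, arXiv:2609.15628.
- [P] G. Pacienza, *Subvarieties of general type on a general projective hypersurface*, Trans. Amer. Math. Soc. 356 (2004).
- [RY] E. Riedl, D. Yang, *Rational curves on general type hypersurfaces*, J. Differential Geom. 116 (2020).
- [V1] C. Voisin, *On a conjecture of Clemens on rational curves on hypersurfaces*, J. Differential Geom. 44 (1996); correction, 49 (1998).
- [V2] C. Voisin, *On some problems of Kobayashi and Lang; algebraic approaches*, Current Developments in Mathematics, 2003.
- [W] B. Wang, *Rational curves on hypersurfaces*, arXiv:1410.3090.
- [X] G. Xu, *Subvarieties of general hypersurfaces in projective space*, J. Differential Geom. 39 (1994).
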